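\documentclass{amsart}
\usepackage{amsmath,amssymb,amsthm}

\newtheorem{thm}{Theorem}[section]
\newtheorem{lem}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}
\newtheorem{cor}[thm]{Corollary}
\theoremstyle{definition}
\newtheorem{defi}[thm]{Definition}
\theoremstyle{remark}
\newtheorem{rmk}[thm]{Remark}

\newcommand{\Z}{\mathbb Z}
\newcommand{\F}{\mathbb F}
\newcommand{\bS}{\mathbb S}
\newcommand{\cA}{\mathcal A}
\newcommand{\cB}{\mathcal B}
\newcommand{\cH}{\mathcal H}
\newcommand{\cK}{\mathcal K}
\newcommand{\cL}{\mathcal L}
\newcommand{\cP}{\mathcal P}
\newcommand{\cV}{\mathcal V}
\newcommand{\cW}{\mathcal W}
\newcommand{\cZ}{\mathcal Z}
\newcommand{\fm}{\mathfrak m}
\DeclareMathOperator{\Ext}{Ext}
\DeclareMathOperator{\End}{End}
\DeclareMathOperator{\Conf}{Conf}
\DeclareMathOperator{\tr}{tr}

\begin{document}

\title{A finite torsion suspension with no $H$-space exponent}
\author{Claude}
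\date{Autonomous unpublished manuscript}
\maketitle

\section{Introduction}

Let $A$ be a connected pointed complex. James modelled $\Omega\Sigma A$ by the free monoid on $A$. Hess, Parent and Scott \cite{HPS} proved the chain-level counterpart: the cobar construction on a simplicial suspension, with the Baues diagonal, is the tensor Hopf algebra on the chains of $A$. Differential Hopf algebras of this kind are a basic tool for bounding torsion in the homotopy of suspensions. The model case is the Moore space $P^n(p^r)=S^{n-1}\cup_{p^r}e^n$. For $p$ odd, the $p^{r+1}$-th power map of $\Omega^2P^n(p^r)$ is null-homotopic \cite{CMN,N}, and there are related results for $p=2$ and $r\geq2$ \cite{T}.

Let $X$ be a simply connected finite complex whose reduced homology is $p$-torsion. We say that $X$ has a \emph{homotopy exponent} if some $p^e$ annihilates $\pi_*X$. It has an \emph{eventual $H$-space exponent} if the $p^e$-th power map of $\Omega^cX$ is null-homotopic for some $c$ and $e$. The second property implies the first, and it is the usual means of proving it. Moore's conjecture \cite{S} asserts that every such $X$ has a homotopy exponent. When $X$ is a double suspension whose identity has order $p^r$, the strong form of Barratt's conjecture \cite{GW} predicts an $H$-space exponent with $c=2$ and $e=r+1$.

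The general results are upper bounds that grow logarithmically, due to Barratt \cite{Ba} for homotopy groups (see also \cite[Appendix A]{BS}) and to Grbi\'c and Wu \cite{GW} for the James filtration. We show that an eventual $H$-space exponent need not exist at all. Put $K_2=\mathbb CP^2$, and $K_p=S^3\cup_{\alpha_1}e^{2p+1}$ for $p$ odd.

\medskip

\noindent{\bf Theorem} (Theorem \ref{thm:main})
Let $p$ be any prime, let $p^r\geq5$ and $n\geq4$, and let $X$ be the six-cell complex
\[
X=P^n(p^r)\vee\bigl(P^n(p^r)\wedge K_p\bigr).
\]
For all $c\geq1$ and $e\geq0$, the $p^e$-th power map of $\Omega^cX$ is essential.

\medskip

This disproves the $H$-space form of Moore's conjecture at every prime. To our knowledge, no rationally trivial simply connected finite complex was known to lack an eventual $H$-space exponent. The maps of large order that we construct have finite complexes as sources, so we do not settle Moore's conjecture for homotopy groups. We do show that it contradicts another long-standing conjecture.

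\medskip

\noindent{\bf Corollary} (Corollary \ref{cor:freyd})
If Freyd's generating hypothesis holds at $p$, then $X$ has no homotopy exponent. Hence Moore's conjecture and the generating hypothesis cannot both be true, at any prime.

\medskip

The proof takes place in the Goodwillie layer of degree $q=p^h$, for $h$ large. The order of the identity of $(S/p)^{\wedge q}$ becomes large once a lattice $\Z^h$ is allowed to permute the factors through $\F_q$. Passing to $\Sigma_q$-orbits normally conceals this. We recover it with a twisted cohomology theory in which $\alpha_1$ becomes the monodromy $z\mapsto z+b$ of the affine line. Polynomials in $z$ then single out the $q$ points of $\F_q$, and so attach distinct labels to the $q$ factors. Section \ref{sec:twist} constructs this theory from Ravenel's spectrum $T(1)$. Section \ref{sec:detect} shows that it retains the cohomology of the lattice in arbitrarily many directions. Section \ref{sec:main} completes the proof.

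The Appendix contains the estimates on the Adams spectral sequence that make this work. They are quantitative relatives of vanishing theorems of Margolis \cite{Ma} and Ravenel \cite{R1}. The use of ultraproducts of spectra follows \cite{BSS}, and the link between exponents and the Lie representations was emphasized by Wu \cite{Wu}.

\section{Notation and background}

Fix a prime $p$ and put $d=2p-2$. Let $\alpha\in\pi_{d-1}S$ be $\alpha_1$ if $p$ is odd and $\eta$ if $p=2$, and let $C=S^0\cup_\alpha e^d$. Let $P=S^0\cup_{p^r}e^1$ with $p^r\geq5$. Under this hypothesis $P$ is a homotopy associative and homotopy commutative ring spectrum \cite{O}.

\subsection{Group actions}

We work with $\infty$-categories. For a discrete group $G$, a \emph{$G$-object} is a functor defined on $BG$. If $G$ acts on $X$ and on a finite set $E$, then it acts on $X^{\wedge E}$ in both ways at once.

\begin{lem}\label{lem:mult}
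Let $\Lambda=\Z^h$ act on $E=(\Z/p)^j$ by translation, through the reduction of $j$ of its coordinates. If $\cZ$ is a commutative monoid in the homotopy category of $\Lambda$-objects in a symmetric monoidal $\infty$-category, then the product $\cZ^{\wedge E}\to\cZ$ underlies a $\Lambda$-map.
\end{lem}
\begin{proof}
The product $\cZ^{\wedge p}\to\cZ$ is cyclically invariant up to a homotopy of $\Lambda$-maps. A choice of homotopy makes it a $(\Lambda\times\Z)$-map, where $\Z$ rotates the factors of the source. Restriction to the graph of a coordinate $\Lambda\to\Z$ settles the case $j=1$. In general, write $E=E_0\times\Z/p$ and use induction to form $(\cZ^{\wedge E_0})^{\wedge\Z/p}\to\cZ^{\wedge\Z/p}\to\cZ$.
\end{proof}

\subsection{The spectrum $T(1)$}

Let $T(1)$ be the free $p$-local $E_1$-ring on the pointed spectrum $S\to C$. Its homology is $\Z_{(p)}[x]$ with $|x|=d$. Its mod $p$ homology is the sub-Hopf algebra $\F_p[\xi_1]$ of the dual Steenrod algebra, or $\F_2[\xi_1^2]$ if $p=2$. There is a map $T(1)\to BP$ that is an isomorphism on $\pi_i$ for $i<2p^2-3$ \cite[\S6.5]{R2}. Hence, for $i\leq2d$, the group $\pi_iT(1)$ is torsion-free, and it is zero if $i$ is odd.

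Let $\bar H$ be the fibre of $S\to H\F_p$, and let $S_s$ be the cofibre of $\bar H^{\wedge s}\to S$. Thus $\{X\wedge S_s\}_s$ is the Adams tower under $X$. Left multiplication by $x$ is a self-map of the right $T(1)$-module $H\F_p\wedge T(1)$, with cofibre $H\F_p$. Write this cofibre as the colimit of finite cell $T(1)$-modules $Z_0\to Z_1\to\cdots$.

\begin{defi}
An integer $n$ has \emph{$k$ blocks with gap $G$} if $n=n_1+\dots+n_k$ with all $n_i>0$, and there are $u_i\geq G$ such that $p^{u_i}$ divides $n_i$ and $n_1+\dots+n_{i-1}<p^{u_i-G}$.
\end{defi}

The following is proved in the Appendix.

\begin{prop}\label{prop:sparse}
Fix $s\geq0$ and $j\in\Z$.
\begin{enumerate}
\item For each finite spectrum $Z$ there is a $c$ such that
\[
\pi_{nd+j}(T(1)\wedge Z\wedge S_{s+1})\to\pi_{nd+j}(T(1)\wedge Z\wedge S_s)
\]
is zero unless $nd$ is a sum of at most $c$ terms of the form $\pm p^i$.
\item Let $k\geq1$ and $j>-k$. For each $i$ there are $i'$ and $G$ such that
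\[
\pi_{nd+j}(Z_i\wedge S_{s+1})\to\pi_{nd+j}(Z_{i'}\wedge S_s)
\]
is zero whenever $n$ has $k$ blocks with gap $G$.
\end{enumerate}
\end{prop}

\subsection{Goodwillie layers and James--Hopf maps}\label{ss:calculus}

The $q$-th derivative $\partial_q$ of the identity of pointed spaces is the dual of $\Sigma\Pi_q^\diamond$, where $\Pi_q$ is the partition complex and $\diamond$ denotes unreduced suspension. It is a wedge of $(q-1)!$ spheres of dimension $1-q$ \cite{J,AM}. Let $\rho$ be the permutation representation of $\Sigma_q$, let $c\geq2$, and put
\[
F(A)=\Omega^c\Sigma^cA,\qquad \cL_c=\Sigma^{-c}\partial_q\wedge S^{c\rho}.
\]
Then $D_qF(A)=\Omega^\infty(\cL_c\wedge A^{\wedge q})_{h\Sigma_q}$. If $A$ is $(u-1)$-connected, the connectivity of $F(A)\to P_qF(A)$ is at least $(q+1)u$ minus a constant independent of $A$ \cite{G2,G3}.

For connected $A$ there is a natural James--Hopf map \cite{CMT}
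\[
j_q\colon F(A)\to\Omega^\infty\Sigma^\infty\bigl(\Conf_q(\mathbb R^c)_+\wedge_{\Sigma_q}A^{\wedge q}\bigr).
\]
Its target is homogeneous of degree $q$, so $j_q$ extends over $P_qF$. By the classification of homogeneous functors \cite{G3}, its restriction to $D_qF$ is induced by a $\Sigma_q$-map $\jmath\colon\cL_c\to\Sigma^\infty\Conf_q(\mathbb R^c)_+$.

\begin{lem}\label{lem:retract}
For any homomorphism $\Z^h\to\Sigma_q$ with $h<c$, the map $\jmath$ has a $\Z^h$-equivariant retraction.
\end{lem}
\begin{proof}
The homology of $\Conf_q(\mathbb R^c)$ is free and lies in degrees $i(c-1)$, $0\leq i<q$. The top group has rank $(q-1)!$ and is spanned by iterated Browder brackets. These are the Hurewicz images of iterated Whitehead products \cite{C}. On a wedge of $q$ spheres, the Whitehead products involving each sphere once lie in the $q$-th cross effect of $F$. Since $P_qF$ and $D_qF$ have the same $q$-th cross effect, $\jmath$ is onto in top homology. It is therefore an isomorphism there, by rank.

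The cofibre of $\jmath$ thus has cells of dimension at most $(c-1)(q-2)$. The spectrum of maps from it to $\Sigma\cL_c$ is $(c-1)$-connected. Since $B\Z^h$ has dimension $h<c$, the connecting map is equivariantly null.
\end{proof}

\subsection{The Lie representation}

Let $q=p^h$, and let $E=\F_q$ act on itself by translation, so that $E\subset\Sigma_q$. For $q=8,9$, the next lemma should be compared with the computations of \cite{BDEM}.

\begin{lem}\label{lem:trace}
The lattice $H_{1-q}(\partial_q)$ has an $E$-equivariant endomorphism whose trace is prime to $p$.
\end{lem}
\begin{proof}
In this proof we use genuine $E$-spectra. Let $X=\Sigma^\infty\Sigma\Pi_q^\diamond$. For each subgroup $H\leq E$, the geometric fixed point spectrum $\Phi^HX$ is a nontrivial wedge of spheres of a single dimension \cite[\S1]{AB}. So all geometric fixed points of $DX\wedge X$ are connective. By isotropy separation and induction on $H$, all its fixed point spectra are connective, and $[X,X]^E\to[\Phi^EX,\Phi^EX]$ is onto.

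Choose $f\colon X\to X$ such that $\Phi^Ef$ is the projection to one sphere. The trace of $f$ lies in the Burnside ring of $E$, and its marks are the Lefschetz numbers of the maps $\Phi^Hf$. As $E$ is a $p$-group, these are congruent modulo $p$. The underlying Lefschetz number is therefore $\pm1$ modulo $p$. Now dualize.
\end{proof}

\section{A translation action on $T(1)$}\label{sec:twist}

Fix $h\geq2$ and $q=p^h$. We use the following notation for the rest of the paper.
\begin{itemize}
\item $\F=\F_{q^3}$, and $W$ is its ring of Witt vectors.
\item $\Gamma$ is the additive group of $W$, with the discrete topology. We write $\gamma_b$ for $b\in W$ regarded as an element of $\Gamma$.
\item $\mu=\F^\times\subset W^\times$ acts on $\Gamma$ by multiplication.
\item $\Lambda\cong\Z^h$ is a lattice in $W(\F_q)\subset\Gamma$ with $\Lambda/p=\F_q=E$.
\item $\bS$ is the finite \'etale $E_\infty$-algebra over the $p$-complete sphere with $\pi_0\bS=W$.
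\end{itemize}
In this section we work with $\bS$-modules, and we base change $C$ and $T(1)$ without changing their names. Chains and homology of an $\bS$-module $N$ refer to $HW\wedge_\bS N$. Since $|\mu|$ is prime to $p$, every $\mu$-object splits into \emph{weights} $n\in\Z/(q^3-1)$, where $\zeta\in\mu$ acts in weight $n$ by $\zeta^n$.

\subsection{The construction}

A dense lattice $\Z^{3h}\subset\Gamma$ induces an isomorphism on mod $p$ homology. So $B\Gamma$ has the same $\bS$-cohomology as a torus. For a finitely generated $W$-module $N$ with trivial action, $H^*(\Gamma;N)$ is $N$ tensored with an exterior algebra on classes $\lambda_0,\dots,\lambda_{3h-1}$. Here $\lambda_i\colon\Gamma\to W$ is the $i$-th power of Frobenius, and it has weight $-p^i$. A torus splits stably into spheres, so each $\lambda_i$ lifts to an element of $\pi_{-1}\bS^{B\Gamma}$ of the same weight. Let $\xi$ be such a lift of $\lambda_0$.

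The free $E_1$-algebra $Q=\bS[t]$ on a class of degree $d$ is a graded $E_2$-algebra \cite[\S3.4]{L2}. Let $\mu$ act on $Q$ through the grading, with $t$ of weight $1$, and let $\Gamma$ act trivially. Then
\[
\theta=\alpha+t\xi\in\pi_{d-1}Q^{h(\Gamma\rtimes\mu)}.
\]

\begin{defi}
Let $R$ be the free $E_1$-algebra on the pointed object $Q\to Q/\theta$, in the monoidal category of $(\Gamma\rtimes\mu)$-equivariant $Q$-modules.
\end{defi}

By construction $\alpha=-t\xi$ in $\pi_*R^{h\Gamma}$. If we forget the action of $\Gamma$, then $R=Q\wedge T(1)$ and $H_*R=W[x,t]$. The action of $\Gamma$ on $R/t=T(1)$ is trivial.

\subsection{Lifting the relation to the centre}

Let $B_j$ be the $j$-skeleton of the simplicial classifying space of $\Gamma$, which is preserved by $\mu$. For a $\Gamma$-object $N$, write $N(B_j)$ for its spectrum of sections over $B_j$.

\begin{lem}\label{lem:obstruction}
Let $j\leq3h-2$. Let $o\in\pi_{2d}R(B_{j+1})$ have weight $w\in\{0,1\}$, and suppose that $o$ vanishes at the base point. Then $o|_{B_j}$ is zero if $w=1$, and is a multiple of $\alpha$ if $w=0$.
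\end{lem}
\begin{proof}
The obstructions to the vanishing of $o|_{B_j}$ lie in the weight $w$ part of $H^s(\Gamma;\pi_{2d+s}R)$, for $1\leq s\leq j$. Filter the coefficients by powers of $t$. The pieces are
\[
\lambda_{i_1}\cdots\lambda_{i_s}\,t^b\,\pi_{2d+s-bd}T(1),\qquad b\equiv w+p^{i_1}+\dots+p^{i_s}\pmod{q^3-1}.
\]
As $s\leq3h-2$, the sum on the right is less than $q^3-1$, so $b$ is at least this sum. For $s=1$, the homotopy group has odd degree at most $d+1$, and it vanishes. For $s\geq2$ its degree is negative, with one exception: $p=2$, $w=0$ and the piece $\lambda_0\lambda_1t^3\pi_0T(1)$. This piece is represented by the $W$-multiples of $t\xi\cdot t^2\xi'=-\alpha t^2\xi'$, where $\xi'$ lifts $\lambda_1$. After we subtract such a multiple from $o$, all obstructions vanish.
\end{proof}

Let $\cZ$ be the centre of $R$ over $\bS$, that is, the endomorphism object of the bimodule $R$. It is an $E_2$-algebra in $\Gamma$-objects with a ring map $\cZ\to R$ \cite[\S5.3.1]{L1}.

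\begin{prop}\label{prop:centre}
There is a lift $\tilde t\in\pi_d\cZ^{h\Lambda}$ of $t$ such that $\alpha+\tilde t\xi=0$.
\end{prop}
\begin{proof}
Let $\cZ_Q$ be the endomorphism object of $R$ as a bimodule in $Q$-modules. It maps to $\cZ$ over $R$, so it suffices to work in $\cZ_Q$. Since $R$ is free, there is a cofibre sequence of bimodules $R\wedge_Q\Sigma^dQ\wedge_QR\to R\wedge_QR\to R$. It gives an equivariant fibre sequence
\[
\cZ_Q\longrightarrow R\overset{\mathrm{ad}}{\longrightarrow}\Sigma^{-d}R,
\]
whose boundary we denote by $\partial$. In homology $\mathrm{ad}$ is the commutator with $x$, which is zero. Note also that $\pi_{2d}R$ is torsion-free and embeds in homology.

It follows that $\mathrm{ad}(t)$ vanishes at the base point. By Lemma \ref{lem:obstruction}, $t$ lifts to a class $t'\in\pi_d\cZ_Q(B_{3h-2})$, which we may take of weight $1$. The class $\alpha+t'\xi$ maps to zero in $R$, so it equals $\partial o$ for some $o\in\pi_{2d}R(B_{3h-2})$ of weight $0$. At the base point, $\partial$ is injective on $\pi_{2d}R$ and $\partial o=\alpha$ is torsion. Hence $o$ vanishes there.

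By Lemma \ref{lem:obstruction}, $\alpha+t'\xi=\alpha z$ over $B_{3h-3}$, where $z$ has degree $0$ and lies in the image of $\partial$. The bimodule endomorphism $1-z$ fixes the unit of $R$, so it is invertible. Put $\tilde t=(1-z)^{-1}t'$. Finally, $B\Lambda\to B\Gamma$ factors through $B_{3h-3}$, since $h\leq3h-3$.
\end{proof}

Let $V$ be the cofibre of $\xi\colon\Sigma^{-1}\bS\to\bS$. Then $H_0V$ has a basis $e_0,e_1$ with $\gamma_be_0=e_0$ and $\gamma_be_1=e_1+be_0$.

\begin{cor}\label{cor:compare}
Let $\ell\geq1$, and put $Y=C^{\wedge\ell}$, $\cV=V^{\wedge\ell}$ and $M=\ell q$. There are $\Lambda$-maps
\[
u\colon Y^{\wedge E}\to R\wedge\cV^{\wedge E},\qquad v\colon\Sigma^{Md}\cV^{\wedge E}\to R\wedge Y^{\wedge E}
\]
with the following property. On setting $x=0$ and $t=1$ in homology, they become the $q$-th tensor powers of mutually inverse isomorphisms between $H_*Y$ and $H_0\cV$.
\end{cor}
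\begin{proof}
The relation $\alpha=-\tilde t\xi$ gives $\Lambda$-maps of cofibres $u_0\colon C\to\cZ\wedge V$ and $v_0\colon\Sigma^dV\to\cZ\wedge C$. On the bottom and top cells, $u_0$ is $(1,-\tilde t)$ and $v_0$ is $(\tilde t,-1)$. Map to $R$ and set $x=0$, $t=1$ in homology. The composite of $u_0$ and $v_0$ becomes a unipotent triangular matrix. We make it the identity by adding to $v_0$ a $W$-multiple of the map $\tilde t$ from the top cell to the bottom cell. Now take $\ell$-th smash powers and multiply in $\cZ$. Then take $E$-th smash powers, apply Lemma \ref{lem:mult}, and map to $R$.
\end{proof}

\section{Detection in Koszul cohomology}\label{sec:detect}

Let $I$ be the augmentation ideal of $W[\Lambda]=\pi_0\bS[\Lambda]$. Given $y_1,\dots,y_m\in I$ and a $\Lambda$-object $N$ in $\bS$-modules, write $N/(y)$ for the smash product over $\bS[\Lambda]$ of $N$ with the cofibres of the $y_i$.

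\begin{thm}\label{thm:detect}
Fix positive integers $m,w,a,e$. For all sufficiently large $h$ there are $y_1,\dots,y_m\in I$, linearly independent in $\F\otimes_WI/I^2$, with the following property.

Let $N$ be a $\Lambda$-object whose underlying $\bS$-module is finite, with cells in dimensions between $-w$ and $w$. Let $0\leq M\leq q^3/3$, and let $f\colon\Sigma^{Md}N\to R$ be a $\Lambda$-map with $p^ef=0$. Let $c_0\in H^0(N;W/p^a)$ be the pullback of the class dual to the monomial $t^M$. Then $c_0$ extends to a class in $H^0(N/(y);W/p^a)$ that is killed by $p^e$.
\end{thm}

The proof occupies this section. We suppose that the property fails for infinitely many $h$, for the elements $y_i$ defined below. We choose a counterexample $(N,M,f)$ for each such $h$, and a nonprincipal ultrafilter on the set of these $h$. All objects now depend on $h$, except for $m,w,a,e$.

\subsection{The operators}

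Put $\cA=\bS[\Gamma]$ and $\cA_0=W[\Gamma]$, and let $\fm$ be the kernel of the augmentation $\cA_0\to\F$. Then $\fm/\fm^2=\F\cdot p\oplus(\F\otimes_{\F_p}\F)$. It has a basis consisting of $p$ and elements $\delta_0,\dots,\delta_{3h-1}\in\fm$, with $\delta_i$ of weight $p^i$.

For $0\leq n<q^3-1$, let $\|n\|$ be the sum of the base $p$ digits of $n$. If $n$ is congruent modulo $q^3-1$ to a sum of $j$ powers of $p$, then $\|n\|\leq j$. So the weight $n$ does not occur in $\fm^j/\fm^{j+1}$ for $j<\|n\|$. As in Stickelberger's theorem, we conclude that
\begin{equation}\label{eq:digits}
\text{every element of weight $n$ in $\cA_0$ lies in $\fm^{\|n\|}$.}
\end{equation}

Put $B=\lfloor\sqrt h\rfloor$ and $u_i=i\lfloor h/(m+1)\rfloor$ for $1\leq i\leq m$. In the augmentation ideal of the group ring of $W(\F_q)\subset\Gamma$, choose $y_i^0$ with nonzero image in $\F\otimes_{\F_p}\F_q$, on which $\zeta\in\F_q^\times$ acts by $\zeta^{p^{u_i}}$. These images are linearly independent. Since $\Lambda$ is dense in $W(\F_q)$, we may choose $y_i\in I$ with $y_i\equiv y_i^0$ modulo $\fm^B$.

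Let $D_{i,n}$ be the weight $n$ component of $y_i^0$ in $\cA_0$. It vanishes unless $n\equiv p^{u_i}$ modulo $q-1$. Let $G_i$ be the set of $n\in[0,q^3-1)$ that satisfy this congruence and have $\|n\|<B$. By \eqref{eq:digits},
\begin{equation}\label{eq:yprime}
y_i\equiv y_i':=\sum_{n\in G_i}D_{i,n}\pmod{\fm^B}.
\end{equation}

\begin{lem}\label{lem:blocks}
For large $h$, every $n\in G_i$ satisfies $\|n-1\|\geq B$. A sum of $k$ integers taken from $k$ different sets $G_i$ is less than $q^3-1$, and it has $k$ blocks with a gap that tends uniformly to infinity with $h$.
\end{lem}
\begin{proof}
Write $n\in G_i$ as a sum of fewer than $B$ powers of $p$, and read the exponents in $\Z/h$. Repeatedly replace $p$ equal powers by one copy of the next power. After fewer than $B$ steps we reach the base $p$ expansion of $n$ modulo $q-1$, which is $p^{u_i}$. So the nonzero digits of $n$ occupy positions in $[u_i-B,u_i]+\{0,h,2h\}$. These $3m$ intervals are separated from each other, and from $0$, by at least $\lfloor h/(m+1)\rfloor-B$. Both claims follow.
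\end{proof}

Let $\bar R=\Sigma^{-Md}R\wedge_Q(Q/t^{M+1})$, twisted by a character of $\mu$ so that $t^M$ has weight $0$. It is an equivariant left $R$-module, and
\[
\bar R=\bigvee_{n=0}^MR_n,\qquad R_n=\Sigma^{-nd}\,\bS\wedge T(1)\quad\text{of weight }-n.
\]
Put $R_n=0$ for other integers $n$. Since $M\leq q^3/3$, the operator $\delta_i$ maps $R_n$ to $R_{n-p^i}$.

\subsection{Homology in bounded degree and filtration}

For a sequence of spectra $X=(X_h)$, let $[X]$ be its ultraproduct, the filtered colimit of the products of the $X_h$ over the members of the ultrafilter. Define
\[
\cH(X)=\lim_s\ H\Z/p^a\wedge[X\wedge S_s].
\]
This is an exact functor from sequences of spectra to $H\Z$-modules. Smashing with a finite spectrum commutes with ultraproducts. So $\pi_j$ of the $s$-th term is the colimit, over the finite skeleta $Z$ of $H\Z/p^a$, of the ultraproducts of the groups $\pi_j(X_h\wedge Z\wedge S_s)$. We need two natural constructions.
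\begin{enumerate}
\item[(a)] If the $X_h$ are uniformly bounded below, then a single skeleton $Z$ computes all the groups $H_0(X_h;\Z/p^a)$. Hence a sequence of such homology classes defines an element of $\pi_0\cH(X)$.
\item[(b)] The unit of $H\Z/p^a$ extends over $S_a$. Hence a sequence of classes in $H^0(X_h;W/p^a)$ defines a homomorphism from $\pi_0\cH(X)$ to the ultraproduct of the rings $W/p^a$. On the elements given by (a), it is the Kronecker pairing.
\end{enumerate}

Call a sequence of matrices over $\cA_0$ \emph{negligible} if its entries are homogeneous and lie in $\fm^{b_h}$, where $b_h\to\infty$. The sizes of the matrices need not be bounded. By expanding the entries as sums of products, we can write a negligible matrix as a product of any fixed number of negligible matrices.

\begin{lem}\label{lem:negligible}
Let $\phi$ be a sequence of maps between finite wedges of the $R_n$, given by a negligible matrix. Then $\cH(\phi)$ is null as a map of $H\Z$-modules.
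\end{lem}
\begin{proof}
Fix $j$, $s$ and a finite spectrum $Z$. Let $O=\bigoplus O_n$ be the image of $\pi_j(\bar R\wedge Z\wedge S_{s+1})$ in $\pi_j(\bar R\wedge Z\wedge S_s)$. We claim that $\fm^bO=0$ for some $b$ independent of $h$.

The group $O$ is finite and killed by $p^s$. Finite quotients of $\Gamma$ are $p$-groups, so $\fm$ acts nilpotently on $O$. It therefore suffices to bound the length of a monomial $\delta_{i_1}\cdots\delta_{i_b}$ that is nonzero on some $O_n$. The $\delta_i$ commute, so $O_{n-n'}\neq0$ for every subsum $n'$ of $p^{i_1}+\dots+p^{i_b}$. By Proposition \ref{prop:sparse}(1), each $n'd$ is a sum of at most $2c$ terms $\pm p^i$, with $c$ independent of $h$. Adding $\pm p^i$ to a $p$-adic integer creates at most three places where consecutive digits differ. So $n'd$ has at most $6c$ such places.

Let $g=6c+1$. If $b$ is large in terms of $g$, then either $3g$ of the exponents $i_1,\dots,i_b$ are distinct, or one of them occurs $p^{3g}$ times. In both cases some subsum $n'$ is a sum of $g$ powers of $p$ whose exponents differ pairwise by at least $3$. Since $d<p^2$, the digits of $n'd$ then change at least $g$ times. This contradiction proves the claim.

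Thus $\phi$ induces zero on the pro-homotopy groups of the tower defining $\cH$. By the Milnor sequence, a composite of two such maps is zero on $\pi_*\cH$. A composite of two maps of $H\Z$-modules that are zero on homotopy is null. Now factor $\phi$ into four negligible matrices.
\end{proof}

The class $x\in H_dT(1)$ acts on $\cH(X)$ for any sequence $X$ of left $T(1)$-modules.

\begin{lem}\label{lem:pinch}
Let $k\geq1$. Let $X_h$ be a finite wedge of spectra $R_n$, where each $n$ has $k$ blocks with a gap that tends uniformly to infinity with $h$. Then $\pi_j(\cH(X)/x)=0$ for $j>-k$.
\end{lem}
\begin{proof}
By filtering $\Z/p^a$ we may assume that $a=1$. Then
\[
\cH(X)/x=\lim_s\ \operatorname*{colim}_i\ [Z_i\wedge_{T(1)}X\wedge S_s].
\]
By Proposition \ref{prop:sparse}(2), the maps in this tower are zero on $\pi_j$ for all $j>-k$. Apply the Milnor sequence.
\end{proof}

\subsection{Passage to chain complexes}

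A \emph{graded} $\cA$-module means a $\mu$-equivariant one. Let $\cA(n)$ be the free module on a generator of weight $n$. For a graded module $K$, let $\Phi(K)$ be the weight zero part of $K\wedge_\cA\bar R$. Then $\Phi(\cA(n))=R_n$ for $0\leq n<q^3-1$. We treat an ungraded module $K$ by inducing it along $1\to\mu$. The value of $\Phi$ is then all of $K\wedge_\cA\bar R$.

Let $\cP$ be the spectral category whose objects are sequences of finite sums of the $\cA(n)$, and whose mapping spectra are the ultraproducts of the mapping spectra for each $h$. These are Moore spectra of torsion-free groups, because the stable stems are finitely generated. Therefore $H\Z\wedge\cP$ is an ordinary additive category $\cP_0$, namely the ultraproduct of the categories of finite free graded $\cA_0$-modules.

Since $\cH\Phi$ takes values in $H\Z$-modules, it factors through $\cP_0$. It then extends to an exact functor $\Psi$ on bounded complexes in $\cP_0$. Natural transformations extend in the same way. If $K$ is built from objects of $\cP$ by finitely many shifts and cofibres, then $\cH\Phi(K)$ is the value of $\Psi$ on the cellular chain complex of $K$. In particular, $\cH(\bar R/(y))$ is the value of $\Psi$ on the Koszul complex of the $y_i$.

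Filter a bounded complex $K$ by its subcomplexes $K_{\leq k}$.

\begin{lem}\label{lem:ghost}
If $\phi$ is a negligible morphism of $\cP_0$, then $\Psi(K\otimes_{\cA_0}\phi)$ is null as a filtered map.
\end{lem}
\begin{proof}
By Lemma \ref{lem:negligible} it is null on the associated graded, so it lifts to a map that lowers filtration by one. Factor $\phi$ into as many negligible morphisms as $K$ has terms.
\end{proof}

Now let $K$ be the tensor product over $\cA_0$ of the $m$ two-term complexes
\begin{equation}\label{eq:K}
\bigoplus_{n\in G_i}\cA_0(n)\xrightarrow{\ (D_{i,n})\ }\cA_0.
\end{equation}

\begin{prop}\label{prop:inject}
The map $\pi_0\cH(R_0)=\pi_0\Psi(K_{\leq0})\to\pi_0\Psi(K)$ is injective.
\end{prop}
\begin{proof}
The differential of $K$ does not commute with $x$. We first show that $x$ nevertheless extends to a filtered self-map of $\Psi(K)$.

Give the cells $e_0,e_1$ of $V$ the weights $1,0$. The defining null-homotopy of $\theta$ gives a $(\Gamma\rtimes\mu)$-map $\Sigma^dV\to C\wedge R$, and hence a map $\Sigma^dV\wedge\bar R\to C\wedge\bar R$. For a graded module $K'$ we have $K'\wedge_\cA(V\wedge\bar R)\simeq(V^-\wedge K')\wedge_\cA\bar R$, where $V^-$ is $V$ with the inverse action of $\Gamma$. Put $V_0=H_0V^-$. Using the projection $H\Z\wedge C\to H\Z$, we obtain a natural transformation
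\begin{equation}\label{eq:action}
\Sigma^d\Psi(V_0\otimes K')\longrightarrow\Psi(K')
\end{equation}
for bounded complexes $K'$ in $\cP_0$. If $K'$ is free on elements $\kappa$, then $V_0\otimes K'$ is free on the $e_0\otimes\kappa$ and the $e_1\otimes\kappa$. On the summand generated by the $e_1\otimes\kappa$, the map \eqref{eq:action} is $\pm x$.

For $D=\sum c_b\gamma_b$ put $D'=\sum c_b\,b\,\gamma_b$. In $V_0\otimes K'$ we have
\[
e_1\otimes D\kappa=D(e_1\otimes\kappa)+D'(e_0\otimes\kappa).
\]
Let $\tilde K_k\subset V_0\otimes K_{\leq k}$ be the subcomplex generated by the $e_1\otimes\kappa$ with $\deg\kappa\leq k$ and the $e_0\otimes\kappa$ with $\deg\kappa<k$, where $\kappa$ runs over the basis of $K$. Then $\tilde K_k$ is the fibre of the filtered chain map
\[
\epsilon=\sum_{i,n}D'_{i,n}\,\iota_{i,n}\colon K_{\leq k}\longrightarrow\Sigma\,(e_0\otimes K_{\leq k-1}).
\]
Here $\iota_{i,n}$ is contraction with the generator of $\cA_0(n)$ in the $i$-th factor \eqref{eq:K}, and is itself a chain map. The element $D'_{i,n}$ has weight $n-1$, so it lies in $\fm^B$ by \eqref{eq:digits} and Lemma \ref{lem:blocks}. Thus $\epsilon$ factors through the tensor product of $K$ with a negligible column, and $\Psi(\epsilon)$ is null by Lemma \ref{lem:ghost}.

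A null-homotopy gives a filtered section $\Psi(K_{\leq k})\to\Psi(\tilde K_k)$. Composing it with the map to $\Psi(V_0\otimes K_{\leq k})$ and with \eqref{eq:action} gives a filtered map $\tilde x\colon\Sigma^d\Psi(K)\to\Psi(K)$. The map $\tilde K_k/\tilde K_{k-1}\to V_0\otimes(K_{\leq k}/K_{\leq k-1})$ kills the generators $e_0\otimes\kappa$. Hence $\tilde x$ induces $\pm x$ on the associated graded.

For $k\geq1$, the $k$-th graded piece of $\Psi(K)/\tilde x$ is $\Sigma^k\cH(X)/x$, where $X$ satisfies the hypothesis of Lemma \ref{lem:pinch} by Lemma \ref{lem:blocks}. This piece has no homotopy in positive degrees. So $\pi_0(\cH(R_0)/x)\to\pi_0(\Psi(K)/\tilde x)$ is injective. Finally, $\cH(R_0)$ is the limit of a tower of connective spectra and $d\geq2$, so $\pi_{-d}\cH(R_0)=0$. Hence $\pi_0\cH(R_0)\to\pi_0(\cH(R_0)/x)$ is injective as well.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:detect}]
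Let $\mathrm{ev}$ be the homomorphism on $\pi_0\cH(\bar R)$ that (b) attaches to the class dual to $t^M$. It factors through the projection to $\pi_0\cH(R_0)$. We claim that $\mathrm{ev}$ vanishes on the kernel of
\[
\pi_0\cH(\bar R)\to\pi_0\cH(\bar R/(y)).
\]
By \eqref{eq:yprime} and Lemma \ref{lem:ghost}, $y_i$ and $y_i'$ induce the same endomorphism of $\pi_*\Psi$ of any Koszul complex on $m-1$ elements. So replacing the $y_i$ by the $y_i'$, one at a time, does not change the kernel. The Koszul complex of the $y_i'$ maps to $K$ as an ungraded complex, by the diagonal in degree one of each factor. In degree zero, this map induces the projection $\bar R\to R_0$. The claim now follows from Proposition \ref{prop:inject}.

We return to the counterexamples $(N,M,f)$. The ring $W/p^a$ is self-injective, so $H^0(-;W/p^a)$ is the dual of $H_0(-;W/p^a)$. As $c_0$ has no extension of the required kind, there is $z\in H_0(N;W/p^a)$ with $\langle c_0,z\rangle\neq0$ whose image in $H_0(N/(y);W/p^a)$ is divisible by $p^e$. By (a), these classes define an element $f_*z\in\pi_0\cH(\bar R)$ with $\mathrm{ev}(f_*z)\neq0$. But its image in $\pi_0\cH(\bar R/(y))$ is zero, since $p^e$ kills the map $N/(y)\to\bar R/(y)$ induced by $f$. This contradicts the claim.
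\end{proof}

\section{Norms, James--Hopf maps and the exponent}\label{sec:main}

\subsection{Tensor powers of a Moore complex}

For a finite set $E'$, let $\cK_r$ be the $E'$-th tensor power of the complex $W\xrightarrow{p^r}W$, placed in degrees $1$ and $0$. This is the exterior algebra on $W[E']$, with differential $g\mapsto p^r$ for $g\in E'$.

\begin{lem}\label{lem:order}
Let $m=a^2$, and let $\Z^m$ act on $E'=(\Z/p)^m$ by translation. Suppose that $c\in H^0(\Z^m;\cK_1/p^a)$ has nonzero image in $H_0(\cK_1/p^a)=\F$. If $p^ec=0$, then $p^a$ divides $p^e\,a!$.
\end{lem}
\begin{proof}
The kernel of the ring map $H^0(\Z^m;\cK_1/p^a)\to\F$ is nilpotent, by the hypercohomology spectral sequence. So $c$ is a unit, and $p^e\cdot1=0$.

Write $E'=E_1\times\dots\times E_a$ with each $E_i$ of rank $a$. Let $T_i$ be the augmentation $\Z[E_i]\to\Z$, regarded as a complex in degrees $1$ and $0$, and define $T$ similarly for $E'$. Consider the map $\cK_1/p^a\to T^{\otimes a}\otimes W/p^a$ that vanishes in degrees above $a$ and is given in degree $j\leq a$ by
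\[
g_1\wedge\dots\wedge g_j\longmapsto p^j\sum_{\sigma\in\Sigma_a}\sigma(g_1\otimes\dots\otimes g_j\otimes1\otimes\dots\otimes1),
\]
with Koszul signs. It is an equivariant chain map that sends $1$ to $a!$. Compose it with the projection to $T_1\otimes\dots\otimes T_a\otimes W/p^a$.

The transfer $H^1(p\Z^a;\Z)\to H^1(\Z^a;\Z)$ is injective. The long exact sequence therefore shows that $H^0(\Z^a;T_i)=\Z/p^a$, generated by $1$. This isomorphism is realized by a map from the derived invariants of $T_i$ to $\Z/p^a$ in the derived category of $\Z$. Tensoring these $a$ maps and multiplying, we obtain a homomorphism $H^0(\Z^m;\cK_1/p^a)\to W/p^a$ that sends $1$ to $a!$.
\end{proof}

\subsection{The order of the norm}

\begin{thm}\label{thm:norm}
For every $e\geq1$ there are $h$ and $\ell$ with the following property. Put $q=p^h$, let $j$ be any integer, and let $\Lambda$ act through $E\subset\Sigma_q$ on
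\[
\cW=\partial_q\wedge(\Sigma^jP\wedge C^{\wedge\ell})^{\wedge q}.
\]
If $\nu\colon\cW\to\cW$ is a $\Lambda$-map that induces $\sum_{\sigma\in\Sigma_q}\sigma$ on integral homology, then $p^e\nu\neq0$ as a $\Lambda$-map.
\end{thm}
\begin{proof}
Choose $a\geq r$ such that $p^a$ does not divide $p^e\,a!$. We may take $a=p^i-1$ with $i$ large, since then $v_p(a!)\leq a-i$. Put $m=a^2$ and $w=p^m$. Take $h$ so large that Theorem \ref{thm:detect} applies and that $M=\ell q\leq q^3/3$, where $\ell=qp^a-1$.

Choose $m$ of the coordinates of $\Lambda$ such that the $y_i$ remain linearly independent under the projection $\Lambda\to\Z^m$. Let $E\to E'=(\Z/p)^m$ be the induced projection. Lemma \ref{lem:mult}, applied to $P$ and the remaining coordinates, gives a $\Lambda$-map $P^{\wedge E}\to P^{\wedge E'}$ of degree one on the bottom cell.

Suppose that $p^e\nu=0$. Base change to $\bS$, and put $\cL=\partial_q\wedge S^{j\rho}$. Let $L$ be the only nonzero homology group of $\cL$, and let $U=H_0\cV$. Using Corollary \ref{cor:compare}, the bottom cell of $P^{\wedge E}$ and the product of $R$, form
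\begin{multline*}
\Sigma^{Md}\cL\wedge\cV^{\wedge E}\xrightarrow{\ v\ }R\wedge\cL\wedge Y^{\wedge E}\longrightarrow R\wedge\cW\xrightarrow{\ \nu\ }R\wedge\cW\\
\xrightarrow{\ u\ }R\wedge\cL\wedge\cV^{\wedge E}\wedge P^{\wedge E}\longrightarrow R\wedge\cL\wedge\cV^{\wedge E}\wedge P^{\wedge E'}.
\end{multline*}
This is adjoint to a $\Lambda$-map $f\colon\Sigma^{Md}N\to R$ with $p^ef=0$, where $N$ is the dual of $\End(\cL\wedge\cV^{\wedge E})\wedge P^{\wedge E'}$. The cells of $N$ have dimensions between $-w$ and $0$. Its cochain complex with coefficients in $W/p^a$ is
\[
\mathcal E=\End(L\otimes U^{\otimes E})\otimes\cK_r/p^a.
\]
By Corollary \ref{cor:compare}, the class $c_0\in H_0\mathcal E=\End(L\otimes U^{\otimes E})/p^r$ is $\sum_\sigma\sigma\otimes\sigma$.

By Theorem \ref{thm:detect}, $c_0$ lifts to a class killed by $p^e$ in the Koszul cohomology of $\mathcal E$ with respect to $\bar y_1,\dots,\bar y_m$. The bar denotes the antipode of $W[\Lambda]$. We now construct an equivariant map $\mathcal E\to\cK_1/p^a$, in the derived category, that is nonzero on $c_0$.

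Send $e_0\mapsto1$ and $e_1\mapsto z$, and multiply. This maps $U$ onto the polynomials in $z$ of degree at most $\ell$, on which $\gamma_b$ acts by $z\mapsto z+b$. Since $\ell+1$ is a power of $p$, all $\binom\ell i$ are units, so the map is an isomorphism on symmetric tensors. Let $\omega\in U$ be the symmetric tensor corresponding to $(1-z^{q-1})^{p^a}$. Let $\varphi\colon U\to\F$ be evaluation at $z=0$, modulo $p$. The subgroup $p\Lambda$ fixes $\varphi$, and it fixes $\omega$ modulo $p^a$. Their translates $\varphi_g$ and $\omega_g$ are therefore indexed by $g\in E$, and
\begin{equation}\label{eq:delta}
\varphi_g(\omega_{g'})=\begin{cases}1&\text{if }g=g',\\0&\text{otherwise.}\end{cases}
\end{equation}

By Lemma \ref{lem:trace}, $L$ has an equivariant endomorphism $\tau$ whose trace is a unit. Use $\psi\mapsto\tr(\tau\psi)$ on $\End L$, and evaluate on the invariant vector $\bigotimes_g\omega_g$. This gives a map $\mathcal E\to U^{\otimes E}\otimes\cK_r/p^a$.

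Let $E''$ be the kernel of $E\to E'$. The map $\bigotimes_{g\in E''}\varphi_g\colon U^{\otimes E''}/p^r\to\F$ is equivariant for the kernel of $\Lambda\to E'$. Its derived tensor induction to $\Lambda$, taken over $W$, is a map $U^{\otimes E}\otimes\cK_r\to\cK_1$ that induces $\bigotimes_{g\in E}\varphi_g$ on $H_0$. By \eqref{eq:delta}, the composite $\mathcal E\to\cK_1/p^a$ sends $c_0$ to
\[
\sum_{\sigma\in\Sigma_q}\tr(\tau\sigma)\prod_{g\in E}\varphi_g(\omega_{\sigma^{-1}g})=\tr(\tau)\neq0\in\F.
\]

The action of $W[\Lambda]$ on $\cK_1/p^a$ factors through the localization of $W[\Z^m]$ at the kernel of the augmentation to $\F$. In this local ring, the $\bar y_i$ differ from the standard generators of the augmentation ideal by an invertible matrix. So the Koszul cohomology of $\cK_1/p^a$ is $H^*(\Z^m;\cK_1/p^a)$. We have produced a class satisfying the hypotheses of Lemma \ref{lem:order}, contrary to the choice of $a$.
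\end{proof}

\subsection{The six-cell complex}

\begin{thm}\label{thm:main}
Let $p^r\geq5$ and $n\geq4$, and let $X=P^n(p^r)\vee(P^n(p^r)\wedge K_p)$. For all $c\geq1$ and $e\geq0$, there is a finite complex $Z$ and an element of $[\Sigma^cZ,X]$ that is not killed by $p^e$. In particular, the $p^e$-th power map of $\Omega^cX$ is essential.
\end{thm}
\begin{proof}
We may increase $e$ and $c$. So take $h$ and $\ell$ as in Theorem \ref{thm:norm}, and assume that $c>h$. By the Hilton--Milnor theorem, $\Omega X$ has
\[
\Omega\Sigma\bigl(P^{n-1}(p^r)^{\wedge i}\wedge K_p^{\wedge\ell}\bigr)
\]
as a retract for every $i>\ell$. Since $P$ is a ring spectrum, the bottom Moore space of $P^{n-1}(p^r)^{\wedge i}$ is a stable retract. It is an actual retract, because $n\geq4$ puts us in the stable range. Hence, for arbitrarily large $u$, there is a $(u-1)$-connected finite complex $A$ with $\Sigma^\infty A\simeq\Sigma^uP\wedge C^{\wedge\ell}$ such that $F(A)=\Omega^c\Sigma^cA$ is a retract of $\Omega^cX$.

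Put $\cW=\cL_c\wedge A^{\wedge q}$. Up to suspension, this is one of the objects of Theorem \ref{thm:norm}. The finite spectrum $\cW_{h\Lambda}$ has its cells within a distance of $qu$ that is independent of $u$. For large $u$ it is therefore the suspension spectrum of a finite double suspension $Z$. Moreover, by the connectivity estimate in \S\ref{ss:calculus}, the composite
\[
Z\to\Omega^\infty\cW_{h\Lambda}\to\Omega^\infty\cW_{h\Sigma_q}=D_qF(A)\to P_qF(A)
\]
then lifts to a map $g\colon Z\to F(A)$.

Follow the stable adjoint of $j_qg$ by the norm map, restriction to $\Lambda$, and the retraction of Lemma \ref{lem:retract}. This gives
\begin{multline*}
\bar\nu\colon\cW_{h\Lambda}\to\cW_{h\Sigma_q}\overset{\jmath}{\longrightarrow}\bigl(\Sigma^\infty\Conf_q(\mathbb R^c)_+\wedge A^{\wedge q}\bigr)_{h\Sigma_q}\\
\longrightarrow\bigl(\Sigma^\infty\Conf_q(\mathbb R^c)_+\wedge A^{\wedge q}\bigr)^{h\Sigma_q}\longrightarrow\cW^{h\Lambda}.
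\end{multline*}
Give the source and target of $\bar\nu$ the trivial action. Then the composite
\[
\nu\colon\cW\to\cW_{h\Lambda}\overset{\bar\nu}{\longrightarrow}\cW^{h\Lambda}\to\cW
\]
is a $\Lambda$-map whose underlying map is $\sum_\sigma\sigma$. By Theorem \ref{thm:norm}, $p^e\bar\nu\neq0$. Since $Z$ is a suspension, composition with $j_q$ is a homomorphism. So $p^eg\neq0$ in $[Z,F(A)]$, which is a retract of $[\Sigma^cZ,X]$.
\end{proof}

Freyd's generating hypothesis at $p$ \cite{F} states that a map of finite $p$-local spectra is null if it induces zero on homotopy groups.

\begin{cor}\label{cor:freyd}
If the generating hypothesis holds at $p$, then the homotopy groups of $X$ contain elements of order $p^e$ for every $e$.
\end{cor}
\begin{proof}
We keep the notation of the last proof and let $u$ vary. The reduced class of $\rho$ in $KO(B\Lambda)$ has finite order, since $\rho$ becomes trivial on a finite cover. So the $\Lambda$-objects $\Sigma^{-qu}\cW$ fall into finitely many equivalence classes. Maps between two finite torsion spectra form a finite group. Hence, up to isomorphism, there are only finitely many maps $\Sigma^{-qu}\bar\nu$.

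By the generating hypothesis, $p^e\bar\nu$ is nonzero on some $z\in\pi_{qu+j}\cW_{h\Lambda}$, with $j$ bounded independently of $u$. For large $u$, the class $z$ comes from $\pi_{qu+j}Z$. Then $p^e(g\circ z)\neq0$ in $\pi_*F(A)$, which is a retract of $\pi_{*+c}X$.
\end{proof}

\begin{rmk}
The chain Hopf algebra of \cite{HPS} does not determine whether an $H$-space exponent exists. Write $X=\Sigma A$. Then $A$ is a suspension with the integral homology of a wedge $A'$ of three Moore spaces. By \cite{HPS}, the cobar Hopf algebras of $\Sigma A$ and $\Sigma A'$ are primitively generated tensor algebras on chain equivalent complexes. They are therefore quasi-isomorphic as Hopf algebras. For $p$ odd, $\Omega^2\Sigma A'$ has exponent $p^{r+1}$, by \cite{N} and the Hilton--Milnor theorem. By Theorem \ref{thm:main}, no iterated loop space of $\Sigma A$ has an exponent.
\end{rmk}

\begin{rmk}
The argument needs $P$ to be homotopy associative and homotopy commutative. It leaves open the cases $p^r=2,3,4$, and it says nothing about the mod $2$ Moore space.
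\end{rmk}

\appendix

\section{Sparseness in the Adams spectral sequence of $T(1)$}

Here we prove Proposition \ref{prop:sparse}. Homology is taken modulo $p$. For a comodule $N$ over a Hopf algebra $\cB$ we write $\Ext_\cB(N)$ for $\Ext_\cB(\F_p,N)$. The \emph{stem} of $\Ext^{s,t}$ is $t-s$.

\subsection{Degrees}

Let $A_*$ be the dual Steenrod algebra, and let $\cB=A_*/\!/H_*T(1)$. Consider the May spectral sequence of $\cB$ \cite[\S3.2]{R2}. Its generators of types $a$, $h$ and $b$ have stems $2p^\beta-2$, $2p^\beta-2p^{\beta'}-1$ and $2p^\beta-2p^{\beta'}-2$. For $p=2$, the generators $h_{i,0}$ are of the first type and the others are of the second. So $\Ext^s_\cB(\F_p)$ is concentrated in stems of the form
\begin{equation}\label{eq:stem}
\sum_{i=1}^{s'}\bigl(2p^{\beta_i}-2p^{\beta_i'}-\varepsilon_i\bigr),
\end{equation}
where $s'\leq s$, the exponents are nonnegative, $\varepsilon_i\in\{0,1,2\}$, and $\beta_i'=0$ whenever $\varepsilon_i=0$.

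\begin{lem}\label{lem:arith}
Given $s$ and $j$, there is a $G$ with the following property. If $n$ has $k\geq1$ blocks with gap $G$, and $nd+j$ has the form \eqref{eq:stem} with all $\beta_i\geq G$, then $j\leq-k$.
\end{lem}
\begin{proof}
Choose $g$ with $p^g>|j|+4s+1$, and put $G=(2s+1)g+2$. Call an interval $[v,v+g)$ \emph{empty} if it contains none of the exponents $\beta_i,\beta_i'$. Any $(2s+1)g$ consecutive integers contain an empty interval.

Choose an empty interval $[v,v+g)\subset[1,G)$. Reducing \eqref{eq:stem} modulo $p^{v+g}$ shows that
\[
j+\sum_{\beta_i'<v}2p^{\beta_i'}+\sum_i\varepsilon_i
\]
is divisible by $p^{v+g}$. Its absolute value is less than $p^{v+g}$, so it is zero. Each index $i$ contributes at least $1$, so $j\leq-s'$. Moreover,
\begin{equation}\label{eq:high}
nd=\sum_i2p^{\beta_i}-\sum_{\beta_i'\geq v}2p^{\beta_i'}.
\end{equation}

Let $n=n_1+\dots+n_k$ and $u_1,\dots,u_k$ be as in the definition of blocks. For $2\leq l\leq k$, choose an empty interval $[v_l,v_l+g)\subset[u_l-G+2,u_l)$. The terms of \eqref{eq:high} with exponent below $v_l$ have a sum of absolute value at most $4sp^{v_l}$. This sum is congruent modulo $p^{v_l+g}$ to $d(n_1+\dots+n_{l-1})$, which is less than $p^{v_l}$. The two are therefore equal. So the $v_l$ divide the terms of \eqref{eq:high} into $k$ groups, with the positive sums $dn_1,\dots,dn_k$. Each group contains a positive term, whence $s'\geq k$.
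\end{proof}

\subsection{Removing the generators of low degree}

\begin{lem}\label{lem:ext}
Let $N\subset\cB$ be a finite subcomodule, and let $s\geq0$, $k\geq1$ and $j>-k$. There are a finite subcomodule $N'\supset N$ of $\cB$ and an integer $G$ such that $\Ext^s_\cB(N)\to\Ext^s_\cB(N')$ is zero in stem $nd+j$ whenever $n$ has $k$ blocks with gap $G$.
\end{lem}
\begin{proof}
Take $G$ from Lemma \ref{lem:arith}, and let $b\geq G$. Let $\cB_2\subset\cB$ be the sub-Hopf algebra generated by the Milnor generators of index at most $b$. Let $\cB_1\subset\cB_2$ be generated by their $p^b$-th powers. The May generators for $\cB_1$ and for $\cB/\!/\cB_2$ all have $\beta\geq b$.

The Hopf algebra $\Theta=\cB_2/\!/\cB_1$ is finite, and $\cB_2\cong\Theta\otimes\cB_1$ as a $\Theta$-comodule by the Milnor--Moore theorem. Take $b$ so large that $N\subset\cB_2$ and that $N$ lies below the first positive degree of $\cB_1$. Then $N\subset\Theta\otimes1$. Let $N_1\subset\cB_2$ be a finite $\cB$-subcomodule containing $\Theta\otimes1$. By change of rings, the map
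\[
\Ext_{\cB/\!/\cB_1}(N)\to\Ext_{\cB/\!/\cB_1}(N_1)
\]
factors, as a map of vector spaces, through $\Ext_{\cB/\!/\cB_1}(\Theta)=\Ext_{\cB/\!/\cB_2}(\F_p)$. Its image $J$ is thus a $\cB_1$-comodule whose bidegrees occur in $\Ext_{\cB/\!/\cB_2}(\F_p)$.

Now compare the Cartan--Eilenberg spectral sequences
\[
\Ext_{\cB_1}\bigl(\Ext_{\cB/\!/\cB_1}(-)\bigr)\Longrightarrow\Ext_\cB(-)
\]
for $N$ and $N_1$. The map of $E_2$-terms factors through $\Ext_{\cB_1}(J)$. In total cohomological degree $s$, this group is concentrated in stems of the form \eqref{eq:stem} with all $\beta_i\geq b$. By Lemma \ref{lem:arith} it vanishes in stem $nd+j$. So in this stem, $\Ext^s_\cB(N)\to\Ext^s_\cB(N_1)$ raises the Cartan--Eilenberg filtration.

We must iterate this with a fixed $b$, so that the filtration stays the same. Let $N_0=N$ and let $N_1\subset\dots\subset N_{s+1}$ be the finite subcomodules of $\cB_2$ obtained as follows. The elements of $\cB_1$ are primitive over $\cB/\!/\cB_1$, and for $\cB_2$ itself change of rings gives
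\[
\Ext_\cB(\cB_2)=\Ext_{\cB/\!/\cB_2}(\F_p),
\]
which vanishes in degree $s$ and stem $nd+j$ by Lemma \ref{lem:arith}. It remains to see that a finite subcomodule of $\cB_2$, independent of $n$, already kills the classes in question.

For this, use the Cartan--Eilenberg spectral sequence of $\cB_2\subset\cB$ only through the following observation. Any finite subcomodule $N_i\subset\cB_2$ lies in $\Theta\otimes\cB_1^{\leq D}$ for some $D$, where $\cB_1^{\leq D}$ is the part of $\cB_1$ in degrees at most $D$. Let $N_{i+1}\subset\cB_2$ be a finite subcomodule containing this subspace. The argument above applies to $N_i\to N_{i+1}$, except that the stems \eqref{eq:stem} are now shifted by the degree $\delta$ of an element of $\cB_1^{\leq D}$. Such a $\delta$ is a nonnegative multiple of $p^b$, and $\delta\leq D$.

The proof of Lemma \ref{lem:arith} still applies if $nd+j-\delta$ has the form \eqref{eq:stem}, provided that we enlarge the gap required of $n$ by $\log_pD$. Indeed, its first step takes place modulo a divisor of $p^b$, and again gives $j\leq-s'$. In its second step, $nd$ is replaced by $nd-\delta$, so $dn_1$ is replaced by $dn_1-\delta$, which is still positive and no larger. Hence each map $N_i\to N_{i+1}$ raises the same Cartan--Eilenberg filtration in degree $s$ and stem $nd+j$. That filtration has $s+1$ steps, so we may take $N'=N_{s+1}$ and the largest of the $s+1$ gaps.
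\end{proof}

\subsection{Proof of Proposition \ref{prop:sparse}}

For any bounded below spectrum $X$, the image of $\pi_j(X\wedge S_{s+1})$ in $\pi_j(X\wedge S_s)$ has a natural filtration. Its quotients are subquotients of the Adams $E_2$-groups in stem $j$ and filtrations $0,\dots,s-1$.

For (1), the $E_2$-term of $T(1)\wedge Z$ is $\Ext_\cB(H_*Z)$. Its stems differ from those of \eqref{eq:stem} by the dimension of a cell of $Z$. So $nd$ is a sum of a bounded number of terms $\pm p^i$ whenever the map is nonzero.

For (2), $H_*Z_i$ is a finitely generated $H_*T(1)$-module in $A_*$-comodules. By the structure theorem for relative Hopf modules, it is coinduced from the finite $\cB$-comodule $N_i=H_*Z_i/x$. So the $E_2$-term of $Z_i$ is $\Ext_\cB(N_i)$. The colimit of the $N_i$ has the same $\Ext$ as the $A_*$-comodule $A_*$, and it is therefore isomorphic to $\cB$. The system $\{N_i\}$ is thus ind-isomorphic to the system of finite subcomodules of $\cB$.

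By Lemma \ref{lem:ext}, for each $i$ there is a map $Z_i\to Z_{i'}$ that is zero on $E_2$ in stem $nd+j$ and filtrations below $s$, provided the gap of $n$ is large enough. A composite of $s$ such maps has the required property. \qed

\end{document}
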